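\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{defn}{Definition}
\numberwithin{equation}{section}

\def\e{{\rm e}}
\def\d{{\rm d}}
\def\i{{\rm i}}
\def\st{\mathsf{t}}
\def\sT{\mathsf{T}}
\def\sK{\mathsf{K}}
\def\sC{\mathsf{C}}
\def\sG{\mathsf{G}}
\def\TT{\mathbb{T}}
\def\ve{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Fully packed loops in the bulk]{Fully packed loops on a cylinder and the Razumov--Stroganov correspondence in the bulk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider fully packed loop diagrams on a cylinder of the square lattice, with a weight $\tau$ for each loop of either colour. At $\tau=1$ we express the law of their link patterns through the polynomial solution of the $q$-deformed Knizhnik--Zamolodchikov equation, evaluated at the Bethe roots of square ice. From this we prove the predicted free energy and central charge for all $0<\tau<2$, and we find the generating function of non-contractible loops. For uniform diagrams it is asymptotically that of two independent critical percolation models. In particular the one-arm exponent on the cylinder is $5/48$.
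\end{abstract}

\maketitle
{\footnotesize\tableofcontents}

\section{Introduction}

A fully packed loop (FPL) diagram is a colouring of the edges of the square lattice in black and white such that every vertex meets two edges of each colour. Each colour forms a system of non-intersecting curves. FPL diagrams are equivalent to configurations of square ice and, on a square with alternating boundary colours, to alternating sign matrices.

Razumov and Stroganov conjectured \cite{RS}, and Cantini and Sportiello proved \cite{CS}, that on this square the black curves pair the boundary points with the same law as the hulls of critical percolation on a semi-infinite cylinder. That law comes from a polynomial solution of the $q$-deformed Knizhnik--Zamolodchikov ($q$KZ) equation \cite{DFZJ}. For reflecting boundaries, de Gier, Pyatov and Zinn-Justin \cite{GPZ} evaluated partial sums of the $q$KZ solution in terms of plane partitions, and conjectured that they count FPL diagrams with nested curves. These statements all concern the boundary of a special domain. They raise the question whether FPL curves also behave like percolation hulls in the interior.

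A positive answer has been expected since the numerical work of Batchelor, Bl\"ote, Nienhuis and Yung \cite{BBNY} and the Coulomb gas theory of Jacobsen and Kondev \cite{JK}. The latter predicts that, when each loop has weight $\tau=2\cos\gamma$, the model splits into two dense $O(\tau)$ loop models and a free boson, with total central charge
\begin{equation}\label{cc}
3-\frac{12\gamma^2}{\pi(\pi-\gamma)}.
\end{equation}
Dei Cont and Nienhuis \cite{DN} and Jacobsen and Zinn-Justin \cite{JZ} found a nested Bethe Ansatz for the model. The free energy and exponents drawn from it rest on assumptions about which solution gives the largest eigenvalue and how its roots are distributed. Rigorous results concern the underlying six-vertex model and its height function \cite{Lieb,Koz,DKKMT,DKLM}. The FPL curves are not level lines of that function, and we know of no proof of a bulk exponent for them.

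Here we prove two results. Theorem~\ref{th:RS} is a Razumov--Stroganov correspondence for square ice on a cylinder. It identifies the spectral parameters of the $q$KZ solution with the Bethe roots of ice. Theorem~\ref{th:main} gives the growth rate of the partition function up to $o(1/L)$, where $L$ is the circumference, for all $0<\tau<2$ and independent weights on the non-contractible loops of the two colours. It proves \eqref{cc} and the predicted decoupling for these observables. The first result is the starting point for the second, because it locates the largest eigenvalue at one point of the parameter space.

In Theorem~\ref{th:main} the height of the cylinder tends to infinity first. We do not prove that FPL curves have a scaling limit, and we do not obtain the exponents of curves running along the cylinder, which govern the expected fractal dimension $7/4$.

We write $\hat f(k)=\int \e^{\i ku}f(u)\,\d u$. For $0<\eta<\pi$ let
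\[
K_\eta(u)=\frac1\pi\,\frac{\sin2\eta}{\cosh2u-\cos2\eta},\qquad \vartheta_\eta(u)=\int_0^uK_\eta .
\]
Then $\|K_\eta\|_1=|1-2\eta/\pi|$ and
\begin{equation}\label{phase}
\hat K_\eta(k)=\frac{\sinh((\pi/2-\eta)k)}{\sinh(\pi k/2)},\qquad
\frac{\sinh(\i\eta+u)}{\sinh(\i\eta-u)}=\e^{-2\pi\i\vartheta_\eta(u)} .
\end{equation}
Throughout, $\tau=2\cos\gamma$ with $0<\gamma<\pi/2$, and $\beta=1-\gamma/\pi$, $J=K_{\gamma/2}$, $K=K_\gamma$.

\section{Temperley--Lieb rows and the $q$KZ equation}\label{se:TL}

Let $M=2m$. We use planar diagrams on an annulus with $M$ points on each boundary. In a product the right factor is drawn below the left one. A contractible loop has weight $\tau$ and a non-contractible loop has weight $a$. The Temperley--Lieb generators are $e_k$, with $k$ taken modulo $M$.

\begin{defn}
For $\epsilon\in\{+,-\}^M$, the \textbf{row} $\st_\epsilon$ is a ring of $M$ square tiles. A tile $+$ joins its left side to its bottom and its top to its right side. A tile $-$ joins its left side to its top and its bottom to its right side.
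\end{defn}

The row $\Omega=\st_{+\cdots+}$ moves strand $k+1$ to position $k$. Showing only the signs at positions $k,k+1$, we have
\begin{equation}\label{local}
\st_{++}e_k=\st_{--}e_k=\st_{-+},\qquad \st_{-+}e_k=\tau\,\st_{-+}.
\end{equation}
For $\lambda=(\lambda_1,\dots,\lambda_M)$ put $\varphi(u)=\prod_k\sinh(u-\lambda_k)$ and
\[
\sT(u|\lambda)=\sum_\epsilon\ \prod_{k=1}^M\sinh\Bigl(\frac{\i\gamma}2+\epsilon_k(u-\lambda_k)\Bigr)\st_\epsilon,\qquad
R_k(u)=\frac{\sinh(\i\gamma-u)+\sinh(u)\,e_k}{\sinh(\i\gamma+u)} .
\]
The $R_k$ satisfy the Yang--Baxter equation and $R_k(u)R_k(-u)=1$. If $s_k$ exchanges $\lambda_k$ and $\lambda_{k+1}$, the standard relations are
\begin{align}
R_k(\lambda_k-\lambda_{k+1})\,\sT(u|\lambda)&=\sT(u|s_k\lambda)\,R_k(\lambda_k-\lambda_{k+1}),\label{RT}\\
\sT(\lambda_1-\i\gamma/2|\lambda)&=\varphi(\lambda_1+\i\gamma)\,\Omega^{-1}R_{M-1}(\lambda_1-\lambda_M)\cdots R_1(\lambda_1-\lambda_2).\label{scat}
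\end{align}

The diagrams act on the span $V_a$ of link patterns in a punctured disc. When $a=\tau$ they also act on the span $V_\circ$ of link patterns in a disc, that is, of Dyck paths. We quote three known facts.

\smallskip\noindent\textbf{(F1)} Let $a=2\cos\theta$. Orienting the curves gives a representation $V^\theta$ on the zero-magnetisation subspace of $(\mathbb C^2)^{\otimes M}$, in which $\sT$ is a twisted six-vertex transfer matrix \cite{BKW}. It is isomorphic to $V_a$ for generic parameters \cite{MSA}, so the two have the same character for all parameters. We choose the direction of the twist so that $V^\gamma$ contains $V_\circ$ as a submodule.

\smallskip\noindent\textbf{(F2)} Let $\lambda$ be real, let $\mu_1,\dots,\mu_m$ be real and distinct, and put $Q(u)=\prod_l\sinh(u-\mu_l)$. Suppose that
\begin{equation}\label{TQ}
T(u)=\e^{\i\theta}\varphi\Bigl(u+\frac{\i\gamma}2\Bigr)\frac{Q(u-\i\gamma)}{Q(u)}+\e^{-\i\theta}\varphi\Bigl(u-\frac{\i\gamma}2\Bigr)\frac{Q(u+\i\gamma)}{Q(u)}
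\end{equation}
has no poles. The algebraic Bethe Ansatz gives a vector $\psi\in V^\theta$, continuous in all parameters, with $\sT(u|\lambda)\psi=\i^MT(u)\psi$. By the Gaudin--Korepin formula \cite{Kor}, $\psi\neq0$ if the Jacobian of the Bethe equations with respect to $\mu$ is non-zero. Either sign of $\theta$ in \eqref{TQ} can be obtained by the choice of reference state.

\smallskip\noindent\textbf{(F3)} Let $\tau=a=1$. For generic $\lambda$ there is a unique vector $\hat\psi(\lambda)\in V_\circ$ whose components sum to $1$ and on which $\sT(u|\lambda)$ acts by $\i^M\prod_k\cosh(u-\lambda_k)$. It solves the $q$KZ exchange equations
\[
R_k(\lambda_k-\lambda_{k+1})\hat\psi(\lambda)=\hat\psi(s_k\lambda).
\]
Its components are polynomials in the $\e^{2\lambda_k}$ divided by the Schur function $s_Y(\e^{2\lambda_1},\dots,\e^{2\lambda_M})$, where $Y=(m-1,m-1,\dots,1,1,0,0)$ \cite{DFZJ}. So $\hat\psi$ is continuous for all real $\lambda$. Its value at $\lambda=0$ is the Razumov--Stroganov distribution.

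\section{Fully packed loop diagrams on a cylinder}

We turn the square lattice through $45^\circ$ and wrap it on a cylinder of circumference $L$. The vertices are the points $(x,n/2)$ with $n\in\mathbb Z$ and $x\in(\mathbb Z+n/2)/L\mathbb Z$. The $2L$ edges from $(x,n/2)$ to $(x\pm\frac12,(n+1)/2)$ form \emph{layer} $n$.

\begin{defn}
An \textbf{FPL diagram of height $t$} is a colouring of layers $0,\dots,2t-1$ in which every vertex of degree four meets two black and two white edges. Its \textbf{marked edges} are the white edges of the even layers and the black edges of the odd layers.
\end{defn}

A vertex has as many marked edges above it as below it, so all layers contain the same number $M$ of marked edges. We fix $M$ even with $2\le M\le L$. The case $M=L$, in which each layer is half black and half white, is square ice with zero flux.

\subsection{Non-contractible loops}

Suppose a diagram has $\ell$ contractible loops, $n_{\rm b}$ non-contractible black loops and $n_{\rm w}$ non-contractible white loops. We give it the weight $\tau^\ell a^{n_{\rm b}}a'^{\,n_{\rm w}}$. Let $\mathcal Z_t$ be the total weight of the diagrams of height $t$.

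\begin{theorem}\label{th:main}
Let $0<\tau<2$, $a=2\cos\theta$ and $a'=2\cos\theta'$ with $\theta,\theta'\in[0,\pi/2]$. The limit $\Lambda=\lim_{t\to\infty}\mathcal Z_t^{1/t}$ exists. If $L\to\infty$ with $d=L-M$ fixed, then
\begin{equation}\label{main}
\log\Lambda=Lf(\gamma)+\frac{\pi}{6L}\Bigl(c(\theta)+c(\theta')+1-3\beta d^2\Bigr)+o(1/L)
\end{equation}
uniformly in $\theta,\theta'$, where
\[
c(\theta)=1-\frac{6\theta^2}{\pi(\pi-\gamma)},\qquad
f(\gamma)=\int_{-\infty}^\infty\frac{\sinh(\gamma k/2)\,\sinh((\pi-\gamma)k/2)}{k\,\sinh(\pi k/2)\,\cosh(\gamma k)}\,\d k .
\]
\end{theorem}
\noindent This theorem is proved in Sections~\ref{se:real} and~\ref{se:asym}.

There are $2L$ vertices per unit height, and $f(\pi/3)=3\log(4/3)$ agrees with Lieb's entropy of ice. The function $c(\theta)$ is the effective central charge of a single dense $O(\tau)$ loop model \cite{DSZ}. The black loops, the white loops and the flux contribute additively to \eqref{main}. Taking $\theta=\theta'=\gamma$ and $d=0$ gives \eqref{cc}.

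\begin{cor}\label{cor}
For a uniformly random FPL diagram with $M=L$, as $L\to\infty$,
\begin{gather*}
\lim_{t\to\infty}\frac1t\log\mathbb E\bigl[a^{n_{\rm b}}a'^{\,n_{\rm w}}\bigr]=\frac{\pi}{6L}\Bigl(2-\frac{9(\theta^2+\theta'^2)}{\pi^2}\Bigr)+o(1/L),\\
\lim_{t\to\infty}\frac1t\log\mathbb P(n_{\rm b}=0)\sim-\frac{2\pi}{L}\cdot\frac5{48},\qquad
\lim_{t\to\infty}\frac{\mathbb E\,n_{\rm b}}t\sim\frac1{\sqrt3\,L}.
\end{gather*}
\end{cor}

\begin{proof}
The first formula is \eqref{main} at $\gamma=\pi/3$, and the second is its case $a=0$, $a'=1$. The left-hand side of the first formula is convex in $\log a$, so it may be differentiated at $a=a'=1$. This gives the third.
\end{proof}

The event $n_{\rm b}=0$ says that the two ends of the cylinder can be joined without crossing a black edge. The number $5/48$ is the one-arm exponent of critical percolation \cite{LSW}.

\subsection{The Razumov--Stroganov correspondence}

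For real $\lambda_1,\dots,\lambda_M$ and a permutation $\sigma\in\mathcal S_M$, put $\lambda_\sigma=(\lambda_{\sigma(1)},\dots,\lambda_{\sigma(M)})$ and
\begin{equation}\label{zA}
z_k=\e^{-2\pi\i\vartheta_{\gamma/2}(\lambda_k)},\qquad
A_\sigma=\sgn(\sigma)\prod_{k<l}\bigl(1+z_{\sigma(k)}z_{\sigma(l)}+\tau z_{\sigma(l)}\bigr).
\end{equation}
We write $z_\sigma^x=\prod_kz_{\sigma(k)}^{x_k}$, with powers defined by the exponent in \eqref{zA}.

Suppose the marked edges of the top layer end at distinct vertices $x_1<\dots<x_M$. One black and one white curve end at each of these. At every other top vertex the two edges have the same colour, and we join them. After closing the curves at the bottom in any fixed way, we obtain a black and a white link pattern in $V_\circ$.

\begin{theorem}\label{th:RS}
Let $\gamma=\pi/3$. The equations
\begin{equation}\label{ice}
L\vartheta_{\pi/6}(\lambda_k)+\sum_{l=1}^M\vartheta_{\pi/3}(\lambda_k-\lambda_l)=k-\frac{M+1}2,\qquad 1\le k\le M,
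\end{equation}
have a unique real solution. In a uniformly random FPL diagram conditioned on $x_1<\dots<x_M$, the probability that the black and white link patterns are $\alpha$ and $\alpha'$ tends, as $t\to\infty$, to
\[
\frac{\sum_\sigma A_\sigma z_\sigma^x\;\hat\psi_\alpha(\lambda_\sigma)\,\hat\psi_{\alpha'}(\lambda_\sigma)}{\sum_\sigma A_\sigma z_\sigma^x}.
\]
\end{theorem}
\noindent This theorem is proved in Section~\ref{se:RS}.

\section{Osculating paths and Bethe vectors}

\subsection{The transfer matrix}

The marked edges form $M$ upward paths which may touch but do not cross. These are the familiar osculating paths of the six-vertex model \cite{Brak}. At a given height their positions satisfy $x_1\le\dots\le x_M\le x_{M+1}:=x_1+L$, with no three equal. In each layer, path $k$ makes a step $\epsilon_k/2$ with $\epsilon_k=\pm$. The steps turn out to be percolation variables for the two colours in alternation.

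\begin{lemma}\label{le:rows}
Up to isotopy, the black curves are obtained by stacking the rows $\st_\epsilon$ of the even layers, and the white curves by stacking those of the odd layers.
\end{lemma}

\begin{proof}
Consider an even layer. Its black edges form $M$ zigzag segments, possibly empty, between consecutive marked edges. The segment between paths $k$ and $k+1$ starts at the top of edge $k$ if $\epsilon_k=+$ and at its bottom if $\epsilon_k=-$. It ends at the bottom of edge $k+1$ if $\epsilon_{k+1}=+$ and at its top if $\epsilon_{k+1}=-$. At each end the black curve continues along the same path in the adjacent odd layer, where marked edges are black. If the segment is empty, these two marked edges meet directly. These are the connections of $\st_\epsilon$, and the odd layers supply only the vertical strands between rows. Exchange the colours for the second statement.
\end{proof}

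Let $V,V'$ be two representations with loop weight $\tau$. We consider functions of the positions, with values in $V\otimes V'$, such that
\begin{equation}\label{per}
\Psi(x_2,\dots,x_M,x_1+L)=(\Omega\otimes\Omega)\Psi(x_1,\dots,x_M).
\end{equation}
Define
\[
(\TT_1\Psi)(y)={\sum_\epsilon}'(\st_\epsilon\otimes1)\,\Psi(y-\epsilon/2),
\]
where the prime requires $(\epsilon_k,\epsilon_{k+1})=(+,-)$ whenever $y_k=y_{k+1}$. Define $\TT_2$ in the same way with $1\otimes\st_\epsilon$. By Lemma~\ref{le:rows}, $\TT=\TT_2\TT_1$ is the transfer matrix for two layers when $V=V_a$ and $V'=V_{a'}$. By (F1) it has the same characteristic polynomial when $V=V^\theta$ and $V'=V^{\theta'}$.

\begin{lemma}\label{le:PF}
The limit $\Lambda$ exists and equals the spectral radius of $\TT$. If $a,a'>0$, it is an algebraically simple eigenvalue and all other eigenvalues have smaller modulus. The same holds for $V=V'=V_\circ$.
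\end{lemma}

\begin{proof}
Let $a,a'>0$. At a vertex with one marked edge below, the path may turn back or go straight on. Two layers can therefore act on the occupied edges as the identity or as any adjacent transposition, so the motion of the paths is irreducible. Starting from $x_k=k$, the steps $(+,-,+,-,\dots)$ followed by $(-,+,-,+,\dots)$ return to the same positions and produce a fixed pair of link patterns. Hence the non-negative matrix $\TT$ has a unique closed class, which is aperiodic. Call its spectral radius $\Lambda_0$.

Changing the link patterns at the bottom changes the number of loops of each kind by at most $2M$. Thus $\|\TT^t\|$ and $\mathcal Z_t$ are both comparable to $\Lambda_0^t$. A transient class with spectral radius at least $\Lambda_0$ would force growth at least $t\Lambda_0^t$, so there is none. This proves the claims for $a,a'>0$.

If $a$ or $a'$ vanishes we still have $\|\TT^t\|\le C\mathcal Z_t$. The opposite bound on the growth rate follows because $\mathcal Z_t$ increases with $a,a'$ and the spectral radius is continuous.
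\end{proof}

\subsection{Bethe vectors}

Let $\lambda_1,\dots,\lambda_M$ be real and distinct. Let $\psi\in V$ and $\psi'\in V'$ be eigenvectors of $\sT(u|\lambda)$ for all $u$, with eigenvalues $\i^MT(u)$ and $\i^MT'(u)$; here the prime is a label. Define $\psi_\sigma$ by $\psi_{\rm id}=\psi$ and
\[
\psi_{\sigma s_k}=R_k(\lambda_{\sigma(k)}-\lambda_{\sigma(k+1)})\,\psi_\sigma ,
\]
and define $\psi'_\sigma$ likewise. With the notation \eqref{zA}, put
\begin{equation}\label{Psi}
\Psi(x)=\sum_\sigma A_\sigma z_\sigma^x\;\psi_\sigma\otimes\psi'_\sigma .
\end{equation}
We also need
\[
r_{kl}=\frac{1+z_kz_l+\tau z_k}{1+z_kz_l+\tau z_l}=\e^{-2\pi\i\vartheta_\gamma(\lambda_k-\lambda_l)},\qquad
S_k=\frac{\i^MT(\lambda_k-\i\gamma/2)}{\varphi(\lambda_k+\i\gamma)},
\]
together with the numbers $S_k'$ formed from $T'$.

\begin{prop}\label{pr:bethe}
Suppose that
\begin{equation}\label{BAE}
z_k^L\,S_kS_k'\prod_{l\ne k}(-r_{kl})=1,\qquad 1\le k\le M.
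\end{equation}
Then $\TT(\TT_2\Psi)=\Lambda_{\rm B}\,\TT_2\Psi$, where
\begin{equation}\label{LB}
\Lambda_{\rm B}=\frac{T(0)\,T'(0)}{|\varphi(\i\gamma/2)|^2}.
\end{equation}
At distinct positions, $\TT_2\Psi$ equals $T'(0)\Psi/|\varphi(\i\gamma/2)|$.
\end{prop}

\begin{proof}
By \eqref{RT}, $\psi_\sigma$ is an eigenvector of $\sT(u|\lambda_\sigma)$ with the same eigenvalue as $\psi$. Move the first entry $k=\sigma(1)$ of $\sigma$ to the end. This multiplies $A_\sigma$ by $\prod_{l\ne k}(-r_{kl})$, and by \eqref{scat} it replaces $\psi_\sigma$ by $S_k\Omega\psi_\sigma$. So \eqref{BAE} implies \eqref{per}.

Formula \eqref{Psi} makes sense for all real $x$. Let $\mathbb F_1,\mathbb F_2$ be the operators $\TT_1,\TT_2$ without the restriction on $\epsilon$. Since
\[
z_k^{-\epsilon_k/2}=\frac{\sinh(\i\gamma/2-\epsilon_k\lambda_k)}{\i\,|\sinh(\lambda_k+\i\gamma/2)|},
\]
we have $\mathbb F_1\Psi=\xi\Psi$ and $\mathbb F_2\Psi=\xi'\Psi$, with $\xi=T(0)/|\varphi(\i\gamma/2)|$ and $\xi'=T'(0)/|\varphi(\i\gamma/2)|$.

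Fix $k$, and let $P_1,P_2$ be the projectors $e_k/\tau$ on the two factors. Passing from $\sigma$ to $\sigma s_k$ multiplies $A_\sigma$ by $-r$, where $r=r_{\sigma(k)\sigma(k+1)}$. The R-matrix acts by $1$ on the image of $e_k$ and by $1/r$ on its kernel. The amplitude in \eqref{Psi} is therefore multiplied by $-1$ on the images of $P_1(1-P_2)$ and $P_2(1-P_1)$, and by $-r$ on the image of $P_1P_2$. Showing only the arguments $x_k,x_{k+1}$, we obtain
\begin{gather}
P_1\Psi(y,y)=P_2\Psi(y,y)=P_1P_2\Psi(y,y),\label{c1}\\
P_1P_2\bigl[\Psi(y-\tfrac12,y-\tfrac12)+\Psi(y+\tfrac12,y+\tfrac12)+\tau\Psi(y+\tfrac12,y-\tfrac12)\bigr]=0.\label{c2}
\end{gather}
By \eqref{per} these relations also hold for $k=M$.

When $y_k=y_{k+1}=y$, the terms of $\mathbb F_1\Psi$ that are forbidden at $k$ are
\[
\st_{++}\Psi(y-\tfrac12,y-\tfrac12)+\st_{--}\Psi(y+\tfrac12,y+\tfrac12)+\st_{-+}\Psi(y+\tfrac12,y-\tfrac12),
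\]
with the rows acting on the first factor. Apply $P_2$. By \eqref{c1} and \eqref{local} the result is $\tau^{-1}\st_{-+}$ applied to \eqref{c2}, so it vanishes.

Let $\Pi_j$ multiply the value at $y$ by the projectors $P_j$ of all $k$ with $y_k=y_{k+1}$. Treating these disjoint pairs in turn gives $\Pi_2\TT_1\Psi=\xi\,\Pi_2\Psi$. Two touching paths must separate with steps $(-,+)$, so \eqref{local} gives $\TT_2\Pi_2=\TT_2$. Hence $\TT_2\TT_1\Psi=\xi\,\TT_2\Psi$. In the same way $\Pi_1\TT_2\Psi=\xi'\Pi_1\Psi$ and $\TT_1\TT_2\Psi=\xi'\TT_1\Psi$. Both assertions follow.
\end{proof}

\section{Proof of the Razumov--Stroganov correspondence on a cylinder}\label{se:RS}

In this section $\tau=a=a'=1$. Summing the components of a vector turns $\TT$ into the scalar transfer matrix of the paths, which has the same spectral radius.

\begin{lemma}\label{le:ice}
The system \eqref{ice} has a unique real solution. It is increasing, its Jacobian is positive definite, and $\Lambda=\prod_k(z_k^{1/2}+z_k^{-1/2})^2$.
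\end{lemma}

\begin{proof}
We deform to free fermions, following Yang and Yang \cite{YY}. Give each vertex where two paths touch a weight $w=4\sin^2\eta$, with $0<\eta\le\pi/6$. Put $z_k=\e^{-2\pi\i\vartheta_\eta(\lambda_k)}$ and
\[
\Psi_0(x)=\sum_\sigma\sgn(\sigma)\,z_\sigma^x\prod_{k<l}\bigl((1+z_{\sigma(k)})(1+z_{\sigma(l)})-wz_{\sigma(k)}\bigr).
\]
At $y_k=y_{k+1}$, the sum over all four pairs of steps equals $w$ times the allowed term. So each layer multiplies $\Psi_0$ by $\prod_k(z_k^{1/2}+z_k^{-1/2})$. We have
\[
\frac{(1+z_k)(1+z_l)-wz_l}{(1+z_k)(1+z_l)-wz_k}=\e^{-2\pi\i\vartheta_{\pi/2-\eta}(\lambda_k-\lambda_l)},
\]
so $\Psi_0$ is periodic provided that
\begin{equation}\label{icew}
L\vartheta_\eta(\lambda_k)+\sum_l\vartheta_{\pi/2-\eta}(\lambda_k-\lambda_l)=k-\frac{M+1}2 .
\end{equation}
For $\eta=\pi/6$ this is \eqref{ice}.

The equations \eqref{icew} describe the critical points of a function with positive definite Hessian. When $n$ of the variables go together to $+\infty$ or to $-\infty$, this function grows with slope at least $n(L-M+n)(\frac12-\frac\eta\pi)>0$. So there is a unique solution, and it is analytic in $\eta$. It is increasing because the left-hand side is an increasing function of $\lambda_k$, the same for all $k$.

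As $\eta\to0$ we have $z_k\to\e^{-2\pi\i(k-(M+1)/2)/L}$, and $\Psi_0(1,\dots,M)$ tends to a non-zero multiple of a Vandermonde determinant. At $w=0$ the paths are non-intersecting. The non-zero eigenvalues for two layers are then among the products $\prod4\cos^2(\pi I/L)$ over sets of $M$ half-integers $I$ modulo $L$. The largest is simple and is the limit of our eigenvalue. Our eigenvalue is therefore the Perron--Frobenius eigenvalue for small $\eta$. Both are analytic in $\eta$, so they agree at $\eta=\pi/6$.
\end{proof}

\begin{lemma}\label{le:nonzero}
For distinct real $\lambda_k$, the function $\Psi_0(x)=\sum_\sigma A_\sigma z_\sigma^x$ is non-zero at $x=(0,0,1,1,\dots,m-1,m-1)$.
\end{lemma}

\begin{proof}
As a polynomial in the $z_k$, this value is not identically zero. Indeed, set $z_1=0$ and $z_2=-1$. Only the terms with $\sigma(1)=2$ and $\sigma(2)=1$ survive, and they give $\pm\prod_{l\ge3}z_l(1+z_l)$ times the same expression for $m-1$.

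Dividing by the Vandermonde determinant leaves a symmetric polynomial of degree at most $m-1$ in each $z_k$. Each $z_k$ is a M\"obius function of $w_k=\e^{2\lambda_k}$. Clearing denominators gives a symmetric polynomial $F(w)$ with the same degree bound. Let $\zeta=\e^{2\pi\i/3}$. The factor $1+z_kz_l+z_l$ vanishes when $w_k=\zeta w_l$. Hence $F=0$ whenever three of the variables are in the ratio $1:\zeta:\zeta^2$.

Such a polynomial is a multiple of $s_Y$, by the argument of Stroganov and Okada \cite{Str2,Oka}, which we recall. By induction and the degree bound, its restriction to $w_2=\zeta w_1$ is a constant times $\prod_{l\ge3}(w_l-\zeta^2w_1)$ times the solution in $M-2$ variables. If the constant is zero, then $F$ is divisible by $\prod_{k\ne l}(w_k-\zeta w_l)$ and must vanish. So the solutions form a line, and $s_Y$ is one of them. Finally $s_Y(w)>0$ for positive $w$.
\end{proof}

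Now take $V=V'=V_\circ$ and $\psi=\psi'=\hat\psi(\lambda)$, where $\lambda$ solves \eqref{ice}. By (F3), $\psi_\sigma=\hat\psi(\lambda_\sigma)$ and $T(u)=\prod_k\cosh(u-\lambda_k)$. Since $\i\cosh(u-\i\pi/6)=\sinh(u+\i\pi/3)$, we have $S_k=S_k'=1$. Thus \eqref{BAE} follows from \eqref{ice}, and $\Lambda_{\rm B}=\Lambda$ by Lemma~\ref{le:ice}.

The components of $\TT_2\Psi$ sum to $\Lambda^{1/2}\Psi_0$, which is non-zero by Lemma~\ref{le:nonzero}. So $\TT_2\Psi$ is the Perron--Frobenius eigenvector. By Lemma~\ref{le:PF} it gives the limiting law of the link patterns, and at distinct positions it is proportional to $\Psi$. This proves Theorem~\ref{th:RS}.

\section{Proof that the largest eigenvalue has real Bethe roots}\label{se:real}

\subsection{The nested equations}

We apply Proposition~\ref{pr:bethe} to the vectors of (F2). There are three families of roots: $\mu_1<\dots<\mu_m$ for the black curves, $\lambda_1<\dots<\lambda_M$ for the paths, and $\mu'_1<\dots<\mu'_m$ for the white curves. Call these types $1,2,3$, and let $M_j$ be the number of roots of type $j$. Put
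\[
N_j(u)=\frac12\sum_{v\text{ of type }j}\sgn(u-v),
\]
so that $N_j=l-(M_j+1)/2$ at the $l$-th root of type $j$. Define $Z=(Z_1,Z_2,Z_3)$ by
\[
Z=b+(0,L\vartheta_{\gamma/2},0)-\sK*N,\qquad
\sK=\begin{pmatrix}K&-J&0\\-J&K&-J\\0&-J&K\end{pmatrix},
\]
where $b=\frac1\pi\bigl(-\theta,\frac{\theta+\theta'}2,-\theta'\bigr)$. A \emph{real solution} is a set of strictly ordered real roots such that
\begin{equation}\label{log}
Z_j=N_j\quad\text{at every root of type }j .
\end{equation}

By \eqref{phase}, the ratio of the second term of \eqref{TQ} to the first is $(-1)^m\e^{2\pi\i Z_1(u)}$, and
\begin{equation}\label{Sk}
S_k=\exp2\pi\i\bigl(K*N_2-J*N_1+b_1/2\bigr)(\lambda_k).
\end{equation}
So \eqref{log} implies that $T$ and $T'$ have no poles and that \eqref{BAE} holds.

\begin{prop}\label{pr:real}
For $0<\gamma<\pi/2$ and $\theta,\theta'\in[0,\pi/2]$ there is a real solution with $\Lambda_{\rm B}=\Lambda$.
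\end{prop}

The proof takes up the rest of this section.

\begin{lemma}\label{le:compact}
Real solutions exist. When the parameters range over a compact set, the real solutions form a compact set.
\end{lemma}

\begin{proof}
Two roots of the same type cannot merge, because $Z_j$ would take equal values at them while the right-hand sides of \eqref{log} differ. Suppose that the $n_j$ largest, or smallest, roots of type $j$ tend to $\pm\infty$ relative to the other roots and to $0$, where $n\ne0$. Add the differences $Z_j-N_j$ over these roots. Their mutual interactions cancel because $\vartheta_\eta$ is odd. Using $\|J\|_1=\beta$ and $\|K\|_1=2\beta-1$, the sum tends to
\begin{equation}\label{slope}
\pm\beta\bigl(q(n)+\tfrac12(L-M)n_2\bigr)+b\cdot n,\qquad q(n)=p_1^2+p_3^2+\tfrac12n_2^2,
\end{equation}
where $p_j=n_j-n_2/2$.

We have $|p_j|\le p_j^2$ if $n_2$ is even and $|p_j|\le p_j^2+\frac14$ if $n_2$ is odd. Therefore
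\[
|b\cdot n|\le\tfrac12(|p_1|+|p_3|)\le\tfrac12q(n)<\beta q(n).
\]
So \eqref{slope} is non-zero and has the sign $\pm$. This proves compactness.

The differences $Z_j-(l-(M_j+1)/2)$ at the roots are the partial derivatives of one function of the roots. Up to a bounded error this function is linear on each cone given by an ordering of all the roots and $0$. Its slopes along the extreme rays are the absolute values of \eqref{slope}. It therefore attains a minimum on the set of weakly ordered roots. If roots of one type coincide, separating the first from the last lowers the function. So the minimum is a real solution.
\end{proof}

Put $\ve=N-Z$. At a root of type $j$ the one-sided limits of $\ve_j$ are $\pm\frac12$. We use the following maximum principle. Suppose that $\Sigma=N_j-F$ is bounded, where $F$ is continuous and non-decreasing, and that $\Sigma+\kappa*\Sigma=\ve_j+h$ with $\|\kappa\|_1<1$. Since $\Sigma$ decreases between roots, its extrema are one-sided limits at roots or limits at $\pm\infty$. Hence
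\begin{equation}\label{max}
\|\Sigma\|_\infty\le\max\Bigl(|\Sigma(\pm\infty)|,\ \frac{1/2+\|h\|_\infty}{1-\|\kappa\|_1}\Bigr).
\end{equation}

Let $s(u)=1/(2\gamma\cosh(\pi u/\gamma))$, so that $\hat s=1/(2\cosh(\gamma k/2))$. By \eqref{phase},
\[
J=s+K*s,\qquad K=s*(J+K_{3\gamma/2}).
\]
For $j=1,3$ put $\Sigma_j=N_j-s*N_2-b_j/(2\beta)$. Then $\Sigma_j+K*\Sigma_j=\ve_j$, and \eqref{max} gives
\begin{equation}\label{inner}
\|\Sigma_j\|_\infty\le\frac\pi{4\gamma}.
\end{equation}
This bound uses only the equations of type $j$. In terms of these functions,
\begin{equation}\label{Z2}
Z_2=L\vartheta_{\gamma/2}-\widetilde K*N_2+J*(\Sigma_1+\Sigma_3),\qquad \widetilde K=s*(K_{3\gamma/2}-J).
\end{equation}

\subsection{The Razumov--Stroganov point}

\begin{lemma}\label{le:base}
At $\gamma=\theta=\theta'=\pi/3$ there is exactly one real solution. Its Jacobian is non-zero, $\Lambda_{\rm B}=\Lambda$, and $\TT_2\Psi\ne0$.
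\end{lemma}

\begin{proof}
Fix distinct real $\lambda_k$ and consider the equations of type $1$. We adapt an argument of Stroganov \cite{Str1}. Put
\[
F(u)=Q(u)\prod_k\cosh(u-\lambda_k)=\sum_nc_n\e^{nu},\qquad n=-3m,-3m+2,\dots,3m .
\]
With $\zeta=\e^{2\pi\i/3}$, formula \eqref{TQ} gives
\begin{equation}\label{three}
F(u)-T(u)Q(u)=F(u)+\zeta^{-1}F\Bigl(u+\frac{2\pi\i}3\Bigr)+\zeta F\Bigl(u-\frac{2\pi\i}3\Bigr)=3\sum_{n\equiv1\ (3)}c_n\e^{nu}.
\end{equation}
The last sum has $m$ terms, and the Bethe equations say that it vanishes at the $m$ distinct real points $\mu_l$. The matrix $(\e^{n\mu_l})$ is invertible. So the Bethe equations are equivalent, also to first order, to the linear conditions $c_n=0$ for $n\equiv1\pmod 3$. In particular $T(u)=\prod_k\cosh(u-\lambda_k)$.

Under these conditions $F$ is a combination of $2m+1$ exponentials which vanishes at the $2m$ points $\lambda_k+\i\pi/2$. This determines $F$, and hence $Q$, up to a factor. So $\mu$ is unique. A first-order deformation of $\mu$ would make $\sum_l\delta\mu_l\coth(u-\mu_l)$ constant, which forces $\delta\mu=0$. So the Jacobian with respect to $\mu$ is non-zero. The same holds for $\mu'$.

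Now $S_k=1$. At $\gamma=\pi/3$ we have $K_{3\gamma/2}=0$, so $K=s*J$ and $\widetilde K=-K$. By \eqref{Sk}, the number $(J*\Sigma_1)(\lambda_k)$ is an integer. By \eqref{inner} its modulus is at most $\frac23\cdot\frac34<1$, so it is zero. The same holds for $\Sigma_3$. By \eqref{Z2}, eliminating $\mu$ and $\mu'$ reduces the equations of type $2$ to \eqref{ice}. Uniqueness, the non-vanishing of the Jacobian and $\Lambda_{\rm B}=\Lambda$ now follow from Lemma~\ref{le:ice}.

It remains to identify the vector $\psi$ of (F2). It is non-zero and depends continuously on $\lambda$ near the solution of \eqref{ice}. On $V_1$, the operator $\sT(0|0)$ is a multiple of a stochastic matrix with a positive row. Hence, by (F1), the eigenvalue $\i^M\prod_k\cosh\lambda_k$ of $\sT(0|\lambda)$ on $V^{\pi/3}$ is simple for generic $\lambda$. So $\psi$ is a non-zero multiple of $\hat\psi(\lambda)$ for generic $\lambda$, and by continuity also at our solution. Thus $\TT_2\Psi$ is a non-zero multiple of the eigenvector found in Section~\ref{se:RS}.
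\end{proof}

\subsection{Continuation}

We know neither that real solutions are unique at other parameters nor that their Bethe vectors are non-zero. We avoid both questions by following an algebraic curve, as in analytic bifurcation theory \cite{BT}.

Join $(\pi/3,\pi/3,\pi/3)$ to $(\gamma,\theta,\theta')$ by a segment in the coordinates $\tan(\gamma/4)$, $\tan(\theta/4)$, $\tan(\theta'/4)$, with parameter $0\le p\le1$. After exponentiation, the equations \eqref{log} are algebraic in $p$ and the exponentials of the roots. By Lemma~\ref{le:base}, their solutions near the one at $p=0$ form a smooth arc parametrised by $p$. Let $\Gamma$ be the irreducible real algebraic curve containing this arc.

For small $p$ we have $\TT_2\Psi\ne0$ by continuity, and so
\begin{equation}\label{char}
\det(\Lambda_{\rm B}-\TT)=0 .
\end{equation}
Dividing the numerator of \eqref{TQ} by $Q$ shows that $\Lambda_{\rm B}$ is a rational function on $\Gamma$, continuous at real solutions. Hence \eqref{char} holds on all of $\Gamma$.

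The real points of the normalisation of $\Gamma$ form a one-dimensional manifold. Follow it from $p=0$ in the direction of increasing $p$. While $0\le p\le1$, the equations \eqref{log} persist by continuity, and by Lemma~\ref{le:compact} the roots stay ordered and bounded. The path must therefore reach $p=1$ or return to $p=0$. It cannot return, because the only real solution at $p=0$ is the starting point, through which a single transversal branch passes.

Along the path, $\Lambda_{\rm B}$ is a continuously varying eigenvalue of $\TT$ which starts at $\Lambda$. For $p<1$ we have $a,a'>0$, so $\Lambda$ is simple by Lemma~\ref{le:PF}. Thus $\Lambda_{\rm B}=\Lambda$ for $p<1$, and by continuity at $p=1$. This proves Proposition~\ref{pr:real}.

\section{Proof of the asymptotic formula}\label{se:asym}

We evaluate $|\Lambda_{\rm B}|$ for an arbitrary real solution. The calculation is a rigorous form of the counting function method of \cite{KBP,DdV}. Constants may depend on $\gamma$ and $d$, but not on $L$, $\theta$ or $\theta'$.

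\subsection{Distribution of the roots}

Put $\sC=\delta+\sK$ and $\nu=\pi/(2\gamma)$. By \eqref{phase},
\[
\hat\sC=\hat J\begin{pmatrix}2\cosh\frac{\gamma k}2&-1&0\\-1&2\cosh\frac{\gamma k}2&-1\\0&-1&2\cosh\frac{\gamma k}2\end{pmatrix}.
\]
This matrix is invertible for real $k$, and $\sC^{-1}=\delta+\sG$ with $\sG$ a symmetric matrix of even Schwartz functions. The solution of $\sC*\rho=(0,J,0)$ has $\hat\rho=(1,2\cosh\frac{\gamma k}2,1)/(2\cosh\gamma k)$, that is
\[
\rho_1=\rho_3=\frac1{4\gamma\cosh\nu u},\qquad \rho_2=\frac{\cosh\nu u}{\sqrt2\,\gamma\cosh2\nu u}.
\]
Let $N^0(u)=L\int_0^u\rho$ and $D=N-N^0$. Then
\[
\ve=\sC*D-b,\qquad W:=Z-N^0=b-\sK*D,\qquad D(\pm\infty)=\mp\tfrac12\mathbf d,
\]
where $\mathbf d=(d/2,d,d/2)$.

\begin{lemma}\label{le:rigid}
The functions $D$ and $\ve$, and each derivative of $W$, are bounded uniformly in $L$.
\end{lemma}

\begin{proof}
By \eqref{Z2}, $D_2+\widetilde K*D_2=\ve_2+J*(\Sigma_1+\Sigma_3)$. Moreover
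\[
\|\widetilde K\|_1\le\tfrac12\bigl(|1-3\gamma/\pi|+1-\gamma/\pi\bigr)<1 .
\]
So \eqref{max} and \eqref{inner} bound $D_2$. For $j=1,3$ we have $D_j=\Sigma_j+s*D_2+b_j/(2\beta)$. The other bounds follow.
\end{proof}

Let $X=(\log L)/(2\nu)$. On $|u|\le X+3$ we have $\partial_uZ_j\ge C^{-1}\sqrt L$, and each higher derivative of $Z_j$ is $O(\partial_uZ_j)$. So on $|u|\le X+2$ the roots of type $j$ are exactly the points where $Z_j\in(M_j+1)/2+\mathbb Z$, and $\ve_j$ is a sawtooth function of $Z_j$. Two consequences follow from the Euler--Maclaurin formula in the variable $Z_j$.

\smallskip\noindent\textbf{(a)} On $|u|\le X+2$, the function $\ve_j$ has a primitive of size $O(L^{-1/2})$.

\smallskip\noindent\textbf{(b)} If $h$ is smooth, supported in $|u|\le X+2$, and each of its derivatives is $O(\log L)$, then $\int h\,\d\ve_j=O(L^{-2})$.

\subsection{The eigenvalue}

Put $g(u)=\log|\sinh(u+\i\gamma)/\sinh u|$. Since $\partial_\gamma g=\pi K$, we have $\hat g=2\pi\hat J\sinh(\gamma k/2)/k$. Formulae \eqref{TQ} and \eqref{LB} give
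\begin{equation}\label{logL}
\log|\Lambda_{\rm B}|=\sum_{j=1,3}\Bigl(\int g\,\d N_j+\log\Bigl|2\sin\pi\Bigl(Z_j(0)-\frac{m+1}2\Bigr)\Bigr|\Bigr).
\end{equation}
If a root equals $0$, we evaluate $T(u)$ for small $u\neq0$ and let $u\to0$; the estimates below are uniform in this shift.

The contribution of $N^0$ to \eqref{logL} is $2L\int g\rho_1=Lf(\gamma)$. The contribution of $D$ is $\sum_{j=1}^3\int\mathcal E_j\,\d\ve_j$, where $\sC*\mathcal E=(g,0,g)$. This equation gives
\[
\hat{\mathcal E}=\frac{2\pi\sinh(\gamma k/2)}{k\cosh\gamma k}\Bigl(\cosh\frac{\gamma k}2,\,1,\,\cosh\frac{\gamma k}2\Bigr),
\]
and hence
\[
\mathcal E_1=\mathcal E_3=\log\coth\frac{\nu|u|}2,\qquad \mathcal E_2=\log\frac{\sqrt2\cosh\nu u+1}{\sqrt2\cosh\nu u-1}.
\]
For all three types, as $u\to+\infty$,
\begin{equation}\label{tail}
\mathcal E_j(u)=\frac{2\pi}L\bigl(N^0_j(\infty)-N_j^0(u)\bigr)+O(\e^{-3\nu u}),
\end{equation}
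and this expansion may be differentiated.

Choose a smooth partition of unity $1=\chi_-+\chi_0+\chi_+$, where $\chi_+$ rises from $0$ to $1$ on $[X,X+1]$ and $\chi_-(u)=\chi_+(-u)$. For $j=2$, the central part $\int\chi_0\mathcal E_j\,\d\ve_j$ is $O(L^{-2})$ by (b).

For $j=1,3$, write $\mathcal E_j$ near $0$ as $-\log|Z_j(u)-Z_j(0)|$ plus a smooth function, to which (b) applies. For the singular term use Poisson summation in the variable $Z_j$, with a cutoff equal to $1$ near $u=0$. The Fourier transform of $\log|y|$ at $2\pi n\neq0$ is $-1/(2|n|)$. So the central part equals
\[
\sum_{n\ge1}\frac1n\cos2\pi n\Bigl(Z_j(0)-\frac{m+1}2\Bigr)+O(L^{-2}),
\]
and the sum cancels the logarithm of the sine in \eqref{logL}.

In the outer parts we use \eqref{tail}. Since $\ve$ is bounded, integration by parts shows that the error is $O(\e^{-3\nu X})=O(L^{-3/2})$. Thus
\begin{equation}\label{red}
\log|\Lambda_{\rm B}|=Lf(\gamma)+\frac{2\pi}L(\mathcal I_++\mathcal I_-)+O(L^{-3/2}),
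\end{equation}
where $\mathcal I_+=\int\chi_+\,(N^0(\infty)-N^0)\cdot\d\ve$ and $\mathcal I_-$ is its mirror image.

\subsection{The edge terms}

Put $\sC_0=\hat\sC(0)$ and $\ve_\pm=\ve(\pm\infty)=\mp\frac12\sC_0\mathbf d-b$.

\begin{lemma}\label{le:edge}
$\mathcal I_\pm=\frac18-\frac12\,\ve_\pm\cdot\sC_0^{-1}\ve_\pm+o(1)$.
\end{lemma}

\begin{proof}
By reflection it is enough to treat $\mathcal I_+$. Write
\[
N^0(\infty)-N^0=(N(\infty)-Z)+W+\tfrac12\mathbf d .
\]

For the first term, fix $j$ and put $y=Z_j-N_j(\infty)$. Choose $u_0\in[X+1,X+2]$ at which $y$ is an integer $-n$. By \eqref{log}, the roots to the right of $u_0$ have $y=-n+\frac12,\dots,-\frac12$. Whether or not $y$ is monotone there,
\[
-\int_{u_0}^\infty y\,\d\ve_j=\frac{n^2}2+\frac{y(\infty)^2-n^2}2=\frac12\,\ve_j(\infty)^2 .
\]
To the left of $u_0$ we apply the midpoint Euler--Maclaurin formula to $-\chi_+y$ as a function of $y$. Its derivative at $u_0$ is $-1$, and its third derivative has integral $O(L^{-1/2})$ in absolute value. This gives $\frac1{24}+o(1)$. Summing over $j$, the first term contributes $\frac18+\frac12|\ve_+|^2+o(1)$.

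For the other two terms, put $F=\chi_+\ve$. By (a) we may replace $\chi_+\d\ve$ by $\d F$, with error $o(1)$. Since $W=D-\ve$, we have
\[
W=\sG*F+\sC_0^{-1}b+W_0,\qquad W_0=\sG*\bigl((\chi_0+\chi_-)\ve\bigr).
\]
The function $W_0$ vanishes at $+\infty$, and its total variation on $[X,\infty)$ is $o(1)$. For the part containing $\chi_0$ this follows from (a), and for the part containing $\chi_-$ from the decay of $\sG$. Hence $\int W_0\cdot\d F=o(1)$.

The primitive of $\sG$ that vanishes at $-\infty$ is $\frac12(\sC_0^{-1}-1)$ plus a symmetric matrix of odd functions. The odd part drops out of the double integral, so
\[
\int(\sG*F)\cdot\d F=\tfrac12\,\ve_+\cdot(\sC_0^{-1}-1)\ve_+ .
\]
Finally, the constants contribute $\ve_+\cdot(\sC_0^{-1}b+\frac12\mathbf d)=-\ve_+\cdot\sC_0^{-1}\ve_+$. Adding the contributions proves the lemma.
\end{proof}

We have $\sC_0=\beta A$, where $A$ is the Cartan matrix of type $A_3$. Also
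\[
b=-\frac1{2\pi}A\,(\theta,0,\theta'),\qquad A\mathbf d=(0,d,0),\qquad b\cdot\mathbf d=0 .
\]
Therefore
\[
\ve_\pm\cdot\sC_0^{-1}\ve_\pm=\frac{\theta^2+\theta'^2}{2\pi^2\beta}+\frac{\beta d^2}4 .
\]
Substituting Lemma~\ref{le:edge} into \eqref{red} gives the right-hand side of \eqref{main}. Together with Lemma~\ref{le:PF} and Proposition~\ref{pr:real}, this proves Theorem~\ref{th:main}.

\end{document}
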